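# The Memory Cost of Beating Restarted Nonconvex AGD: A Lower Bound for All Randomized Algorithms

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the memory needed to find an $\epsilon$-stationary point of a nonconvex function on $\mathbb R^d$ with Lipschitz gradient and Hessian. Restarted accelerated gradient descent (AGD) uses $O(\epsilon^{-7/4})$ gradients and stores a few vectors. Recent quasi-Newton methods use $O(d^{1/3}\epsilon^{-3/2})$ gradients and store a matrix. We prove that every randomized algorithm with $M$ bits of memory, $d\le M\le d^2$, needs
$$\widetilde\Omega\big(\min\{\epsilon^{-7/4},\ d^{5/3}M^{-2/3}\epsilon^{-3/2}\}\big)$$
queries. We impose no span condition and no limit on computation, and the oracle may return Hessian-vector products. Hence restarted AGD is optimal, up to logarithms, among methods with nearly linear memory as soon as $d\ge\epsilon^{-1/4}$. Moreover, the quasi-Newton rate requires nearly quadratic memory wherever it improves on AGD by more than logarithms. We also obtain a lower bound for linear systems with an arbitrary $M$-bit preconditioner.

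## 1 Introduction

We consider the problem
$$\min_{x\in\mathbb R^d}f(x),$$
where $f$ is nonconvex, bounded below, and has Lipschitz gradient and Hessian. The task is to find an $\epsilon$-stationary point, that is, a point with $\|\nabla f(x)\|\le\epsilon$.

Li and Lin (2022) showed that AGD with a restart rule does this with $O(\epsilon^{-7/4})$ gradients. This rate is now known to be optimal in very high dimension. For $d\ll\epsilon^{-3/4}$, however, methods that maintain a Hessian approximation are faster. Large problems are usually solved by momentum, nonlinear conjugate gradients or limited-memory quasi-Newton methods, because a $d\times d$ matrix is too expensive to keep. We ask whether any method with small memory can share the speedup.

### 1.1 Literature Review

#### 1.1.1 Dimension-free Complexity

Carmon et al. (2017) and Jin et al. (2018) obtained the rate $\epsilon^{-7/4}$ up to logarithms, and Li and Lin (2022) removed the logarithm. Carmon et al. (2021) proved an $\Omega(\epsilon^{-12/7})$ lower bound. Zhou (2026) raised it to $\Omega(\epsilon^{-7/4})$ for deterministic methods, and Zhang et al. (2026) did so for randomized ones. These lower bounds let the dimension grow with $1/\epsilon$.

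#### 1.1.2 Faster Methods in Moderate Dimension

Jiang et al. (2025) gave a quasi-Newton method with complexity $O(d^{1/4}\epsilon^{-13/8})$. Adil et al. (2025), Chen et al. (2026) and Mokhtari and Patitucci (2026) improved this to $d^{1/3}\epsilon^{-3/2}$. On dense problems all of these methods store a $d\times d$ matrix. Wu et al. (2026) proved that $\Omega(d^{1/3}\epsilon^{-3/2})$ queries are necessary when neither the memory nor the norm of the Hessian is bounded.

#### 1.1.3 Lower Bounds under a Memory Constraint

Woodworth and Srebro (2019) asked how memory affects the oracle complexity of Lipschitz convex optimization. Marsden et al. (2022) showed that optimal query complexity needs superlinear memory. Blanchard et al. (2023), Chen and Peng (2023) and Menart et al. (2026) strengthened this to nearly quadratic memory. Their hard functions are maxima of many linear functions, and a query reveals one piece. In our setting a query can reveal a full Hessian-vector product. Lower bounds for such products are known for a single problem without preprocessing (Braverman et al., 2020; Dereziński et al., 2026).

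### 1.2 Contribution

1. We prove a memory-query tradeoff for unconstrained nonconvex optimization with an exact oracle, valid for every randomized algorithm (Theorem 1). To our knowledge, no such bound was known.
2. The tradeoff shows that restarted AGD is optimal among small-memory methods in dimensions where it is not optimal in general. It also shows that the memory of the best quasi-Newton methods is necessary up to logarithms (Corollary 1).
3. We prove that no $M$-bit preconditioner, of whatever form, reduces the cost of solving linear systems below $\widetilde\Omega(\min\{\sqrt\kappa,d^2/M\})$ products (Theorem 2).

Several ideas come from earlier work. The closest is Wu et al. (2026), who also let many consecutive tasks share a random matrix and arrange the tasks in a hierarchy with separate coordinates at each height. Exposing a Gaussian matrix query by query follows Braverman et al. (2020). Running many copies of an algorithm and taking a union bound over its memory is the multi-instance method (see Chung et al., 2020). Lemma 4 is in the spirit of Matsaev's theorems on Volterra operators (Gohberg and Krein, 1970).

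### 1.3 Notations and Assumptions

**Assumption 1.** The gradient of $f$ is $L$-Lipschitz, its Hessian is $\rho$-Lipschitz, and $f(0)-\inf f\le\Delta$.

We put
$$\kappa=\frac{L}{\sqrt{\rho\epsilon}},\qquad T=\frac{\Delta\sqrt\rho}{\epsilon^{3/2}},\qquad \iota=\lceil C_0\log(dκT)\rceil ,$$
where $d,\kappa,T\ge2$ and $C_0$ is a large absolute constant. The letters $c,C$ denote absolute constants, and $\widetilde O$ hides an absolute power of $\iota$. A probability is *negligible* if it is at most $(d\kappa T)^{O(1)}e^{-\iota}$.

We identify $\mathbb C^n$ with $\mathbb R^{2n}$. For a matrix $X$, we write $s_1(X)\ge s_2(X)\ge\cdots$ for its singular values, $X^+$ for its pseudoinverse, and $\operatorname{Re}X=(X+X^*)/2$. A Gaussian matrix of variance $v$ has independent circular complex Gaussian entries of variance $v$.

Besides the usual Gaussian and spherical tail bounds, we use four standard facts.

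- **(F1)** Suppose a Gaussian matrix and its adjoint are applied to adaptively chosen vectors. Given the answers, the block between the orthogonal complements of the queried spans is still Gaussian. Likewise, a Haar unitary remains a Haar isometry between the complements of its known domain and range.
- **(F2)** The squared singular values of a Gaussian matrix, and the eigenvalues of a Haar unitary, form determinantal processes with Hermitian kernels. Thus the number of points in a set is a sum of independent Bernoulli variables, and $\mathbb E\prod_i(1+h(x_i))\le\exp\mathbb E\sum_ih(x_i)$ for $h\ge0$ (Hough et al., 2006).
- **(F3)** A function of an $n\times n$ Haar unitary that is 1-Lipschitz in Frobenius norm deviates from its mean by $t$ with probability at most $2e^{-cnt^2}$ (Meckes and Meckes, 2013).
- **(F4)** For Haar $U$ and $x_1,\dots,x_q\in[0,1)$, we have $\mathbb E\prod_i|\det(I-x_iU)|^{\pm2}\le\prod_{i,j}(1-x_ix_j)^{-1}$. This follows from the two Cauchy identities and the orthonormality of Schur functions (Bump and Gamburd, 2006).

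## 2 Lower Bounds under a Memory Constraint

An *$M$-bit algorithm* has a state in $\{0,1\}^M$ and free access to the time $t$ and to an unlimited random seed. At each step it chooses a point $x$ and a direction $\xi$ from this information. It receives $f(x)$, $\nabla f(x)$ and $\nabla^2f(x)\xi$ exactly, and computes its next state. All these maps may be arbitrary measurable functions. The output counts as a query.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Suppose that $\iota^C\le\min\{d,\kappa\}\le T$ and $d\le M\le d^2$. For every $M$-bit algorithm there is a function satisfying Assumption 1 on which, with probability at least $9/10$, none of the first*
$$\iota^{-C}\min\left\{\frac{\Delta L^{1/2}\rho^{1/4}}{\epsilon^{7/4}},\ \frac{d^{5/3}}{M^{2/3}}\cdot\frac{\Delta\rho^{1/2}}{\epsilon^{3/2}}\right\}=\iota^{-C}\,T\min\left\{\sqrt\kappa,\ \frac{d^{5/3}}{M^{2/3}}\right\}$$
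*queries is $\epsilon$-stationary.*

The first term is the complexity proved by Li and Lin (2022). At $M=d^2$, the second is the quasi-Newton complexity. Comparing the two terms gives the following.

**Corollary 1.** *Let $L=\rho=\Delta=1$, under the conditions of Theorem 1.*

1. *If $M\le d^{5/2}\epsilon^{3/8}$, then $\widetilde\Omega(\epsilon^{-7/4})$ queries are necessary. The same holds if $M=\widetilde O(d)$ and $d\ge\epsilon^{-1/4}$.*
2. *If $d\le\epsilon^{-3/4}/\iota^{C'}$ for a large enough constant $C'$, an algorithm that uses $\widetilde O(d^{1/3}\epsilon^{-3/2})$ queries must have $M=\widetilde\Omega(d^2)$.*

For example, when $d=\epsilon^{-1/2}$, a full matrix gives the rate $\epsilon^{-5/3}$, while $d^{7/4}$ bits give no polynomial improvement over $\epsilon^{-7/4}$.

**Remark 1.**

1. The theorem covers L-BFGS, Anderson acceleration and nonlinear conjugate gradients with any line search, run with $\widetilde O(1)$ bits per number. It also covers methods that store sketches, quantized matrices or any other summary of the past.
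2. The cited upper bounds are proved in exact arithmetic. When we compare them with Theorem 1, we count a stored number as $\widetilde O(1)$ bits. We do not prove a matching upper bound in the range $d^{5/2}\epsilon^{3/8}\ll M\ll d^2$.

### 2.1 Extension to Preconditioned Linear Systems

In the next theorem $\kappa$ is a condition number and $\iota=\lceil C_0\log(d\kappa)\rceil$. The algorithm first sees $A$ and stores $M$ arbitrary bits. It then receives $b$, and can access $A$ only through these bits and through matrix-vector products.

**Theorem 2.** *Let $M\ge d$ and $p=\lfloor\iota^{-C}\min\{\sqrt\kappa,d^2/M\}\rfloor\ge1$, where $C$ is a large absolute constant. There are independent random $A$ and $b$, with $I\preceq A\preceq\kappa I$, such that any randomized algorithm of this kind using $p$ products finds $x$ with $\|Ax-b\|\le\|b\|/100$ with probability at most $1/10$.*

Thus a preconditioner that improves polynomially on conjugate gradients needs more than $d^2/\sqrt\kappa$ bits in the worst case.

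## 3 The Hard Function

The function forces the algorithm through $2^H$ stages in a fixed order. Each stage requires solving a linear system that involves two unitary matrices. One of them, $R$, is the same throughout and is expensive to apply. The other is redrawn after every $m$ stages.

Let $C_2$ be the absolute constant of Lemma 1, let $C_3=3C_2+10$, and let $C_1$ be a large absolute constant. Put
$$n=\lfloor d/8\rfloor,\qquad k=M/d,\qquad a=\iota^{C_1},\qquad p=\big\lfloor a^{-C_3}\min\{\sqrt\kappa,\ d/k^{2/3}\}\big\rfloor .$$
Let $\ell$ be the least power of two with $\ell\ge a\min\{p,k^{1/3}\}$, and put
$$m=\ell^2,\qquad K=am,\qquad \mu=a^3m,\qquad \Lambda=a^5 .$$
Let $H$ be the largest integer with $2^H\le T/a^{3C_2}$. If the constant in Theorem 1 is large, then $p\ge1$, $\ell\ge a$, and
$$Kp+K\ell\le a^{5-C_3}d,\qquad m\le4a^{2-C_3}\min\{d,\kappa\}\le2^H.\tag{1}$$
The symbol $\widetilde O$ never hides powers of $a$.

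### 3.1 The Linear Systems

Let $\beta=\iota^2$ and $\lambda_h=(1-\frac1{8\beta})^h$. Let $J$ be the first index with $\lambda_J\le\iota^5\mu/\kappa$, and put $z=\lambda_J$. Then $J+1\le\iota^3$, $z\le1/4$ and $\kappa z\ge\iota^5\mu/2$.

Let $n_0=\lfloor n/(2\iota^3)\rfloor$. Draw independent $n_0\times n$ Gaussian matrices $G_0,\dots,G_J$ of variance $1/n_0$, and stack them into a matrix $G$ with at most $n/2$ rows. Put
$$A=\mu I+\kappa\sum_{h=0}^J\lambda_hG_h^*G_h .$$
Draw independent $n\times n$ Haar unitaries $R,Q_1,Z_1,Z_2,\dots$, and put $Q_2=Q_1R^*$ and $U_j=R^*Z_j$. For $y=(y_1,y_2)\in\mathbb C^n\times\mathbb C^n$, define
$$q_0(y)=\tfrac12\|y\|^2+\tfrac12\big\langle Q_1y_1-Q_2y_2,\ A(Q_1y_1-Q_2y_2)\big\rangle .$$
The second term vanishes exactly on the graph $y_2=Ry_1$.

The stages $i=1,\dots,2^H$ are grouped into *periods* of $m$ consecutive stages. Let $r=1-1/\ell$ and $r_1=1-a/\ell$. For stage $i$ in period $j$, draw a Gaussian vector $e_i$ of variance $1/n$ and put
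$$b_i=a^{3/2}\ell^{-1/2}(I-r_1U_j)^{-1}e_i,\qquad v_i=\frac{(I-rU_j)^{-1}(I-rU_j^*)^{-1}b_i}{2m},\qquad x_i=(v_i,Rv_i).\tag{2}$$
Since $2m|1-r\lambda|^2=2+2rm|1-\lambda|^2$ for $|\lambda|=1$, the point $x_i$ minimizes
$$q(y)=q_0(y)+rm\|Z_jy_1-y_2\|^2-\operatorname{Re}\langle b_i,y_1\rangle\tag{3}$$
over the graph of $R$.

A tilde denotes rounding of each real coordinate to the grid $e^{-\iota}(\mathbb Z+\zeta)$. The single offset $\zeta$ is uniform in $[0,1]$.

### 3.2 Ordering the Stages

Fix smooth functions $\alpha,\omega,\psi,\phi:[0,\infty)\to[0,1]$ as follows.

- $\alpha$ is nonincreasing, equals $1$ exactly on $[0,0.2]$, and equals $0$ exactly on $[0.4,\infty)$.
- $\omega$ is nondecreasing, $\omega(\tau)=\tau/2$ on $[0,0.6]$, and $\omega=1$ on $[0.8,\infty)$.
- $\psi$ is nonincreasing, $\psi'\le-0.1$ on $[0,5]$, and $\psi=0$ on $[6,\infty)$.
- $\phi$ is nonincreasing, equals $1$ on $[0,1/2]$, and equals $0$ on $[1,\infty)$.

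Fix a smooth radial map $\chi$ that is the identity on the unit ball. Its modulus is a nondecreasing 1-Lipschitz function of $\|y\|$, constant for $\|y\|\ge2$. Write $\chi_B(y)=B\chi(y/B)$.

A *block* is a triple $(S,V,D)$ of two functions and a number, with $0\le S\le D$. Stage $i$ gives the *leaf*
$$S=2\Lambda\big(1-\phi(\|y-\tilde x_i\|^2)\big),\qquad V=-\operatorname{Re}\langle\tilde b_i,\chi_{a^2}(y)_1\rangle,\qquad D=2\Lambda .$$

A *hop* joins two blocks, called its first and second arguments. It has a scale $\sigma$, a variable $w\in\mathbb R^{\iota^2}$ called its *register*, and a uniformly random unit vector $u$ called its *secret*. With $\tau=\|w/\sigma-u\|^2$, and $\alpha,\psi,\omega$ evaluated at $\tau$, it produces
$$\begin{aligned}
S&=(1-\alpha)\Big(S_1+D_2+\sigma-\sigma\,\phi\big(\tfrac{S_1}{\Lambda\sigma}\big)\psi\Big)+\alpha S_2+2\Lambda\sigma\omega,\\
V&=(1-\alpha)V_1+\alpha V_2,\qquad D=D_1+D_2+\sigma+2\Lambda\sigma .
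\end{aligned}\tag{4}$$
When $S_1$ is small, the term containing $\psi$ pulls the register toward the secret. Near the secret, the second block replaces the first.

The *nodes* of scale $1$ are the leaves. A node of scale $\sigma=2,4,\dots,2^H$ is built by two hops of scale $\sigma$. An *inner hop* joins two consecutive nodes of scale $\sigma/2$. An *exit hop* then joins the result to the block $(0,0,0)$. All inner hops of a given scale share one register, and so do all exit hops of that scale. All secrets are independent.

The nodes of scale $m$ are the periods. To the function $V$ of the $j$th such node we add the *period term* $rm\|Z_jy_1'-y_2'\|^2$, where $y'=\chi_{ma^2}(y)$. If $(S,V,D)$ is the root node, we define
$$f=S+V+q_0(y)+\sum_{\text{registers }w}\frac{\|w\|^2}{200\,\sigma_w},\tag{5}$$
where $\sigma_w$ is the scale of the register $w$. This uses $4n+2H\iota^2\le d$ real coordinates, and $f$ ignores the rest.

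The instance is *regular* if the following hold.

- **(R1)** $\|G_h\|\le\beta/10$ for all $h$.
- **(R2)** Any two secrets of one register have squared distance at least $1.6$.
- **(R3)** For each stage $i$, in period $j$, each arc $[s/\ell,(s+1)/\ell)$ with $s\in\mathbb Z$, $|s|\le4\ell$, contains at most $n/\ell$ eigenvalue arguments of $U_j$. The component of $e_i$ in the corresponding eigenspaces has squared norm between $c/\ell$ and $C/\ell$.

By (F2) and (1), regularity fails with negligible probability. For $0\le\varrho<1$ and $|\vartheta|\le\pi$, the quantity $|1-\varrho e^{\mathrm i\vartheta}|$ is comparable to $1-\varrho+|\vartheta|$. Also $\operatorname{Re}(1-re^{\mathrm i\vartheta})^{-1}$ is positive, and is at least $c\ell$ for $|\vartheta|\le1/\ell$. Summing over the arcs in (R3) gives
$$\|b_i\|\le Ca,\qquad \|v_i\|\le C\sqrt a,\qquad \operatorname{Re}\langle v_i,(I-rU_j)^{-1}v_i\rangle\ge c\ell a.\tag{6}$$

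## 4 Proof of the Theorems

### 4.1 Proof of Theorem 1

We fix the seed of the algorithm and draw $f$ at random. Sections 4.1.1 and 4.1.2 show that the algorithm must pass all stages in order. Section 4.1.3 shows that $R$ is expensive to apply. Section 4.1.4 deduces that a typical stage costs more than $p$ queries.

#### 4.1.1 Smoothness and Stationary Points

**Lemma 1.** *There is an absolute $C_2$ such that every regular instance satisfies $\|\nabla^3f\|\le a^{C_2}$, $\|\nabla^2f\|\le\kappa a^{C_2}$ and $f(0)-\inf f\le2^Ha^{C_2}$.*

*Proof.* By (4), a block of scale $\sigma$ has $D\le C\Lambda\iota\sigma$. Regard $S$ in (4) as a function of $(w,S_1,S_2)$. Its derivatives in $S_1$ and $S_2$ are nonnegative and sum to at most $1+C/\Lambda$. All its other partial derivatives of orders one to three are at most $a^{O(1)}$. Indeed, each derivative in $w$ contributes a factor $1/\sigma$, and $\alpha,\psi,\omega$ are constant for $\tau\ge6$.

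Suppose $N_s$ bounds the $s$th derivatives of $S_1$ and $S_2$. By the chain rule, the $s$th derivative of $S$ is bounded by
$$(1+C/\Lambda)N_s+a^{O(1)}(1+N_1+\dots+N_{s-1})^s .$$
There are $2H\le\iota$ layers of hops. Taking $s=1,2,3$ in turn gives the bound $a^{O(1)}$ at the root.

The same argument applies to the part of $V$ that comes from the leaves. It applies to the period terms after we replace $(w,y)$ by $(mw,my)$ and divide by $m^3$, because they pass only through hops of scale greater than $m$. So their third derivatives are at most $a^{O(1)}$ and their second derivatives at most $ma^{O(1)}$. By (R1), $\|\nabla^2q_0\|=\widetilde O(\kappa)$. Finally, $f(0)\le D$ and $f\ge-Ca^3$. ∎

**Lemma 2.** *On a regular instance, if $\|\nabla f\|\le1/100$ at a point, then the exit hop of the root has $\tau\le0.01$ there.*

*Proof.* First, $\|y\|<a^2$. This follows from (6) if $\|y-\tilde x_i\|\le1$ for some $i$. Otherwise $S$ is locally independent of $y$. The period terms are nondecreasing along the ray through $y$, so $\operatorname{Re}\langle\nabla_yf,y\rangle\ge\|y\|^2-Ca\|y\|$, and the bound follows again.

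Call a leaf or hop *active* if, near the point, each hop above it has $\alpha\equiv0$ or $\alpha\equiv1$, according as it lies in that hop's first or second argument. The root's $S$ depends on the $S$ of an active element with a derivative $\gamma\in[1,2]$. The root's $V$ depends on its $V$ with coefficient $1$. We prove by induction that active leaves have $S=0$ and active hops have $\tau\le0.01$. This suffices, since the last hop is always active.

*Active leaves.* With $q$ as in (3), we have
$$\nabla_yf=\nabla q(y)+(b_i-\tilde b_i,0)+\gamma\nabla S .$$
Put $\eta=y-x_i$ and $\|\eta\|_q^2=\langle\eta,\nabla^2q\,\eta\rangle$, so that $\|\eta\|_q^2\ge\|\eta\|^2+\mu\|R\eta_1-\eta_2\|^2$.

The vector $\nabla q(x_i)$ is orthogonal to the graph of $R$. Its norm is at most $C\ell a$, by (6) and the inequality $2rm\|(I-U_j)v_i\|^2\le\langle v_i,b_i\rangle$. Hence
$$|\operatorname{Re}\langle\nabla q(x_i),\eta\rangle|\le C\ell a\|R\eta_1-\eta_2\|\le Ca^{-1/2}\|\eta\|_q .$$
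Moreover, $\nabla S$ is a nonnegative multiple of $y-\tilde x_i$ and vanishes when $\|y-\tilde x_i\|^2\le1/2$. So $\operatorname{Re}\langle\nabla S,\eta\rangle\ge0$. Pairing $\nabla_yf$ with $\eta$ now gives $\|\eta\|_q\le1/10$, and therefore $S=0$.

*Active hops.* The gradient of $f$ in the hop's register is
$$\theta\,(w/\sigma-u)+\frac{w}{100\sigma},\qquad \theta=\frac2\sigma(\gamma\,\partial_\tau S+\partial_\tau V).$$
Since $\alpha'\le0$ and $S_2\le D_2$, (4) gives
$$\partial_\tau S\ge(1-\alpha)\sigma\phi|\psi'|+2\Lambda\sigma\omega' .$$
The derivative $\partial_\tau V=\alpha'(V_2-V_1)$ vanishes for $\tau\ge0.4$. It is at most $Ca^4\sigma$ in absolute value, because $\|y\|<a^2$ and period terms enter only when $\sigma>m$.

Thus $\theta\ge0$ always, $\theta\ge\Lambda$ for $\tau\le0.6$, and $\theta\ge\phi/5$ for $0.6<\tau\le5$. The smallness of the gradient gives $\sqrt\tau\le0.02/(\theta+0.01)$, and in particular $\tau\le4$. So either $\tau\le0.01$, or $\tau>0.6$ and $\phi(S_1/\Lambda\sigma)<1$.

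In the second case the first argument is active, and we apply the induction hypothesis. If that argument is a node, then $S_1\le\Lambda\sigma/200$. If it is the output of an inner hop, the second argument of that hop is active too, and $S_1\le\Lambda\sigma/200+\Lambda\sigma/100$. Either way $\phi=1$, a contradiction. ∎

#### 4.1.2 The Stages Are Passed in Order

Order the leaves and hops by placing each hop between its two arguments. Obtain $f_i$ from $f$ by setting $S=2\Lambda$ at leaf $i$, and $\alpha=\psi=0$, $\omega=1$ at every hop after leaf $i$. Then $f_i$ does not depend on $\tilde x_i$, nor on later leaves, periods or secrets.

The *ideal run* keeps a counter $i$, initially $1$. On a query, it increases the counter for as long as $\|y-\tilde x_i\|\le1$, and then answers using $f_i$. It *ends* when the counter exceeds $2^H$.

**Lemma 3.** *Except with negligible probability, the following holds for the first $2^Hp$ queries. Until the ideal run ends, it agrees with the run on $f$, and none of its queries has $\|\nabla f\|\le1/100$.*

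*Proof.* The event that an ideal query is answered with counter $i$, and that query itself, are determined without the secrets after leaf $i$. A fixed register value has $\tau\le0.8$ with probability at most $e^{-\iota^2/10}$. So we may assume that, at each query, all hops after the current leaf $i$ have $\tau>0.8$. This includes the root's exit hop, so Lemma 2 applies.

It remains to show that $f=f_i$ near the query. There, leaf $i$ has $S=2\Lambda$, and all later hops have $\alpha=0$ and $\omega=1$. Consider a later hop of scale $\sigma$ whose first argument contains leaf $i$. We claim that $S_1\ge\Lambda\sigma$, so that its term containing $\psi$ vanishes.

- If the argument is leaf $i$, then $\sigma=2$ and $S_1=2\Lambda$.
- If it is the output of a hop after leaf $i$, then $\omega=1$ there, and $S_1\ge\Lambda\sigma$.
- Otherwise it is the output of an inner hop whose second argument contains leaf $i$. By (4) it is at least the $S$ of that second argument, which is at least $\Lambda\sigma$ by the first two cases.

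Every other later hop lies in the second argument of one of these hops, and so has no effect. ∎

#### 4.1.3 Few Applications of $R$

For $t>0$, put
$$\mathcal N_t(X)=\prod_i\max\{1,s_i(X)/t\}=\max_{j\ge0}\,t^{-j}\prod_{i\le j}s_i(X).$$
Horn's inequality gives $\mathcal N_{tt'}(XY)\le\mathcal N_t(X)\mathcal N_{t'}(Y)$. Also $\mathcal N_{t+1}(X-I)\le\mathcal N_t(X)$. Throughout, $E\ge1$ is an integer.

**Lemma 4.** *Let $N$ be a nilpotent $P\times P$ matrix and $F(\lambda)=(I-\lambda N)^{-1}$. If $\mathcal N_\beta(F(\lambda_h))\le e^E$ for $h=0,\dots,J$, then $N$ has at most $4E+3P\sqrt z$ singular values above $9\beta/z$.*

*Proof.* We first extend the hypothesis to $[z,1]$. Each $\lambda$ in this interval equals $\lambda_h(1+t)$ for some $h$ and some $|t|\le1/(8\beta)$. The matrix $X=F(\lambda_h)-I$ is nilpotent, and
$$F(\lambda)=(I-tX)^{-1}F(\lambda_h).$$
Put $\beta'=\beta+1$. Write $X=X'+X''$, where $X'$ is obtained by capping the singular values of $X$ at $\beta'$. Then $\prod_i(1+s_i(X'')/\beta')=\mathcal N_{\beta'}(X)\le e^E$.

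For complex $|t|\le1/(2\beta')$, factor
$$I-tX=(I-tX')(I-Y_t),\qquad Y_t=t(I-tX')^{-1}X'' .$$
Then $\prod_i(1+s_i(Y_t))\le e^E$. The function $g(t)=\det(I-Y_t)=1/\det(I-tX')$ is holomorphic and zero-free on this disc, with $g(0)=1$ and $|g|\le e^E$. Harnack's inequality for $E-\log|g|$ gives $|g(t)|\ge e^{-2E}$ for $|t|\le1/(4\beta')$. For such $t$,
$$\mathcal N_1\big((I-Y_t)^{-1}\big)=\frac{\mathcal N_1(I-Y_t)}{|g(t)|}\le e^{3E},\qquad\|(I-tX')^{-1}\|\le\frac43 .$$
Hence $\mathcal N_{4\beta/3}(F(\lambda))\le e^{4E}$ on $[z,1]$. Since $NF(\lambda)=(F(\lambda)-I)/\lambda$, we get $\mathcal N_{3\beta/z}(NF(\lambda))\le e^{4E}$ there.

Now let $B_1,B_2$ hold the top $j$ left and right singular vectors of $N$. Since $\det(I-\lambda N)=1$,
$$\pi(\lambda):=\det\big(B_1^*NF(\lambda)B_2\big)=\pm\det\begin{pmatrix}I-\lambda N&B_2\\B_1^*N&0\end{pmatrix}$$
is a polynomial of degree at most $P$. Chebyshev's extremal inequality gives
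$$s_j(N)^j\le|\pi(0)|\le\Big(\frac{1+\sqrt z}{1-\sqrt z}\Big)^P\max_{[z,1]}|\pi|\le e^{3P\sqrt z+4E}(3\beta/z)^j .$$
So $s_j(N)\le9\beta/z$ whenever $j\ge4E+3P\sqrt z$. ∎

**Lemma 5.** *Let $\Gamma$ be a $\nu\times P$ Gaussian matrix of variance $1/\nu$, with $P\le\nu/10$. Then $\Pr[\mathcal N_{10}(\Gamma^+)>e^E]\le e^{1-\nu E}$.*

*Proof.* Put $s=\nu-P$. The points $x_i=\nu s_i(\Gamma)^2$ have intensity
$$\sum_{i<P}\frac{i!}{(i+s)!}L_i^{(s)}(x)^2x^se^{-x}\le\frac{2^\nu x^s}{s!}.$$
Here we used the bound $|L_i^{(s)}(x)|\le\binom{i+s}{i}e^{x/2}$ for Laguerre polynomials (Abramowitz and Stegun, 1964, 22.14.13). Let $h(x)=(\nu/(100x))^s$ for $x\le\nu/100$, and $h(x)=0$ otherwise. Then $\mathbb E\sum_ih(x_i)\le2^\nu(\nu/100)^{s+1}/s!\le1$. By (F2), $\mathbb E\,\mathcal N_{10}(\Gamma^+)^{2s}\le e$. Markov's inequality finishes the proof. ∎

The next lemma says that few vectors near $\ker G$ can be found. Its failure probability is small enough for a union bound over memory states.

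**Lemma 6.** *Suppose a procedure, initially independent of $G$, adaptively chooses at most $P\le n_0/10$ vectors $u$ and learns $Gu$ and $Au$. Let $\mathcal U$ be their span. Except with probability $\iota^3e^{1-n_0E}$, either (R1) fails or $\mathcal U$ has a subspace $\mathcal U'$ of codimension at most $C(E+P\sqrt z)$ on which*
$$\|Au\|\ge c\iota\mu\|u\|.\tag{7}$$

*Proof.* We may take the queries $u_1,\dots,u_P$ to be orthonormal. Let $\mathsf D$ be the diagonal matrix equal to $\lambda_h$ on the rows of $G_h$. Query $t$ reveals $g_t=Gu_t$ and $G^*\mathsf Dg_t$.

By (F1), the component of $g_t$ orthogonal to $\operatorname{span}\{\mathsf Dg_s:s<t\}$ is a fresh Gaussian vector. Complete it with an independent Gaussian vector inside that span. Then $Y=[g_1\cdots g_P]$ satisfies
$$Y=\Gamma+\mathsf DYN,$$
where $\Gamma$ is Gaussian of variance $1/n_0$ and $N$ is strictly upper triangular. On the rows of $G_h$ this reads $Y_h=\Gamma_hF(\lambda_h)$, and so $F(\lambda_h)=\Gamma_h^+Y_h$.

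By Lemma 5, outside the stated probability we have $\mathcal N_{10}(\Gamma_h^+)\le e^E$ for all $h$. Under (R1), $\|Y_h\|\le\beta/10$, so Lemma 4 applies. It shows that $F(z)$ has at most $4E+3P\sqrt z$ singular values below $1/(10\beta)$. Also $\Gamma_J$ has at most $2E$ singular values below $1/20$.

Hence $\|G_Ju\|\ge\|u\|/(200\beta)$ on a subspace of the stated codimension. On it, $\langle u,Au\rangle\ge\kappa z\|G_Ju\|^2\ge c\iota\mu\|u\|^2$. ∎

A *probe on side* $s\in\{1,2\}$ chooses $y\in\mathbb C^n$ and learns $u=Q_sy$, together with $Gu$, $Au$, $Q_1^*Au$ and $Q_2^*Au$. One probe on each side determines $q_0$ and $\nabla q_0$ at a point.

**Lemma 7.** *Let $P\le n_0/10$. Condition on the restriction of $R$ to a fixed subspace $\mathcal Y_0$ of dimension at most $P$. Suppose a procedure that knows this restriction makes at most $P$ probes, spanning $\mathcal Y_1$ and $\mathcal Y_2$ on the two sides. Put $\mathcal Z=\mathcal Y_0+Q_1^*(\ker G)^\perp$. Except with probability $\iota^4e^{-n_0E}$, either (R1) fails or, on a subspace of $\mathcal Y_1\times\mathcal Y_2$ of codimension at most $C(E+P\sqrt z)$,*
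$$\operatorname{dist}(y_1,\mathcal Z)\le C\|Ry_1-y_2\|+\frac C\iota(\|y_1\|+\|y_2\|).\tag{8}$$

*Proof.* Given $Q_1$ and $Q_2$, Lemma 6 applies to the span $\mathcal U$ of the vectors $u$. Let $\Pi$ project onto $\ker G$. Since $\Pi A=\mu\Pi$, (7) gives
$$\|\Pi Au\|\le(C/\iota)\|Au\|\qquad(u\in\mathcal U').\tag{9}$$

Now condition on $G$ instead, and reveal $Q_1$ on $\mathcal Y_0$. The image $Q_1\mathcal Y_0=Q_2R\mathcal Y_0$ is uniformly random, so we may generate it as the column space of a Gaussian matrix $\Gamma_0$. The remaining parts of $Q_1$ and $Q_2$ are independent Haar isometries.

Whenever a probe leaves the known domain of $Q_s$, generate the new image direction by projecting a fresh Gaussian vector onto the complement of the known range. Let $\Gamma$ consist of $\Gamma_0$ and these vectors, padded to $2P$ columns. It is Gaussian of variance $1/n$ and independent of $G$.

The only other vectors that enter the known ranges lie in $A\mathcal U$. By induction, there are linear maps $y_s\mapsto(c_s,u_s)$ on $\mathcal Y_s$ such that
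$$Q_sy_s=\Gamma c_s+Au_s,\qquad u_s\in\mathcal U,$$
where $c_s$ is supported on the columns of $\Gamma_0$ and those of side $s$.

Lemma 5 shows that $\Pi\Gamma$ has at most $2E$ singular values below $1/30$, except with probability $e^{1-nE/2}$. Gaussian concentration for $(\sum_{i\le E}s_i(\Gamma)^2)^{1/2}$ shows that $\Gamma$ has at most $E$ singular values above $4$, except with probability $e^{-nE}$. So on a coefficient subspace $\mathcal C$ of codimension at most $3E$,
$$\|c\|/30\le\|\Pi\Gamma c\|\le\|\Gamma c\|\le4\|c\|.\tag{10}$$

Let $c_1'$ be the part of $c_1$ on the columns of side $1$. Restrict to the pairs $(y_1,y_2)$ with $c_1,c_1',c_2\in\mathcal C$ and $u_1,u_2\in\mathcal U'$. This has the stated codimension. By (9) and (10),
$$\|Au_s\|\le\|y_s\|+4\|c_s\|\le121\|y_s\|+(C/\iota)\|Au_s\| ,$$
so $\|Au_s\|\le C\|y_s\|$. Apply $\Pi$ to $Q_1y_1-Q_2y_2$, which has norm $\|Ry_1-y_2\|$. This shows that $\|c_1-c_2\|$ is bounded by the right side of (8). Finally, $\|c_1'\|\le\|c_1-c_2\|$ and $\operatorname{dist}(y_1,\mathcal Z)\le\|\Gamma c_1'\|+\|\Pi Au_1\|$. ∎

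#### 4.1.4 The Cost of One Stage

Fix a stage $i^*$ in a period $j^*$, and write $Z=Z_{j^*}$ and $U=U_{j^*}$. Draw $K$ further Gaussian vectors $e^1,\dots,e^K$, and form $b^q,v^q,x^q$ from them as in (2). We extend (R3) to these vectors. Consider the following experiment.

1. Follow the ideal run until the counter reaches the first stage of period $j^*$. Abort if this takes more than $2^Hp$ steps.
2. Continue until the counter reaches $i^*$. Abort if this takes more than $mp$ further steps.
3. For each $q\le K$, restart from the state at the end of step 2, whose query is still unanswered. Answer $p$ queries using $f_{i^*}$ with $\tilde b^q$ in place of $\tilde b_{i^*}$. Copy $q$ *succeeds* if one of its $p+1$ queries has $\|y-\tilde x^q\|\le1$.

Call stage $i^*$ *fast* if steps 1 and 2 do not abort and the ideal run leaves $i^*$ within $p$ more steps. Steps 1 and 2 are independent of $e_{i^*}$. So the number $K'$ of successes satisfies
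$$\mathbb EK'=K\Pr[i^*\text{ is fast}].\tag{11}$$

Steps 2 and 3 need the vectors $\tilde b^q$, and the rounded vectors of the earlier stages of period $j^*$. We compute them from the Neumann series in (2), truncated after $\ell\iota^2$ terms for $r$ and $\ell\iota^2/a$ terms for $r_1$. On a regular instance the errors are at most $d^{O(1)}e^{-\iota^2}$. Because the offset $\zeta$ is random, this changes the rounded vectors with negligible probability. The computation reveals $Z$ on at most $C\iota^2(m\ell+K\ell/a)\le C\iota^2K\ell/a$ vectors, which we call *free*.

Steps 2 and 3 answer at most $2Kp$ queries. An answer involves $Z$ only through $Zy_1$ and $Z^*y_2$, where $y$ is the $\mathbb C^{2n}$-part of the query point or of the query direction. Let $\mathcal Y$ be the span of all these $y_1$ and $Z^*y_2$. Let $\mathcal V$ be the span of $\mathcal Y$ and the free vectors. Then $\dim\mathcal Y\le8Kp$ and $\dim\mathcal V\le n/2$.

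Let $U_0=U\Pi_{\mathcal V}$, where $\Pi_{\mathcal V}$ is the orthogonal projection. For a small absolute constant $\delta$, let $W$ be the number of singular values of $I-U_0$ below $\delta^2$. The next lemma shows that successes force $W$ to be large. The one after it shows that limited memory keeps $W$ small.

**Lemma 8.** *Up to a negligible additive term, $\mathbb EK'\le C(1+\iota^2\,\mathbb EW)/\ell$.*

*Proof.* Put $r_2=1-\delta^2/3$ and
$$\Phi(\lambda)=\frac1{1-r\lambda}\Big(\frac{1-r_2}{1-r_2\lambda}\Big)^{\iota}.$$
The Taylor coefficients of $\Phi$ are nonnegative, $\Phi(0)\le1/n$, and $\Phi'(1)\le2\ell^2$. On the unit circle, the bracket has modulus at most $1$ and differs from $1$ by at most $C|1-\lambda|\le C|1-r\lambda|$. Therefore
$$|\Phi(\lambda)|\le\ell,\qquad|\Phi(\lambda)-(1-r\lambda)^{-1}|\le C\iota\qquad(|\lambda|=1).\tag{12}$$

Condition on all the independent ingredients of the construction other than $Z$, including the vectors $e^q$. Then the experiment reveals $Z$ only through adaptive products. By (F1), given the transcript, $U-U_0$ is a Haar isometry from $\mathcal V^\perp$ to $(U\mathcal V)^\perp$. Its law is invariant under multiplication by a phase, so the conditional mean of $\Phi(U)$ is $\Phi(U_0)$. For $X=\operatorname{Re}\Phi(U_0)$ we obtain
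$$\|X\|\le\ell,\qquad X\succeq-C\iota I,\qquad\mathbb E\operatorname{tr}X=n\Phi(0)\le1 .$$

All but $W$ singular values of $I-r_2U_0$ are at least $2(1-r_2)$. So $(1-r_2)(I-r_2U_0)^{-1}$ is the sum of a matrix of norm at most $1/2$ and a matrix of rank at most $W$. Consequently $\Phi(U_0)$ is the sum of a matrix of norm at most $\ell2^{-\iota}\le1/n$ and a matrix of rank at most $\iota W$. Thus $X$ has at most $2\iota W$ eigenvalues below $-1/n$. Its positive part $X_+$ therefore satisfies
$$\mathbb E\operatorname{tr}X_+\le2+C\iota^2\,\mathbb EW.\tag{13}$$

Each query point is determined by the transcript, and $U\mapsto\Phi(U)$ is $2\ell^2$-Lipschitz. By (F3) and (1), except with negligible probability, every query of step 3 satisfies
$$|\langle y_1,(\operatorname{Re}\Phi(U)-X)y_1\rangle|\le\ell\|y_1\|^2/\iota .$$
If copy $q$ succeeds, one of these queries has $\|y_1-v^q\|\le2$. Then (6), (12) and $\ell\ge a$ give
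$$\langle v^q,X_+v^q\rangle\ge\operatorname{Re}\langle v^q,\Phi(U)v^q\rangle-C\ell\sqrt a-C\ell a/\iota\ge c\ell a .$$

Given $U$ with the eigenvalue counts in (R3), the $v^q$ are independent Gaussian vectors. Their covariance has trace at most $Ca$ and norm at most $Ca\ell/n$. Since $K\ell\le n$, the matrix $[v^1\cdots v^K]$ has squared norm at most $Ca$, except with negligible probability. Summing over the successful copies gives $c\ell aK'\le Ca\operatorname{tr}X_+$. Now apply (13). ∎

**Lemma 9.** *Except with negligible probability, $W=\widetilde O(K\ell/a)$.*

*Proof.* Suppose $\|(I-U_0)v\|\le\delta^2\|v\|$, and put $v'=\Pi_{\mathcal V}v$. Then $\|v'\|=\|U_0v\|\ge(1-\delta^2)\|v\|$, and hence $\|Uv'-v'\|\le2\delta\|v'\|$. So $\mathcal Y$ has a subspace $\mathcal Y'$ with
$$\dim\mathcal Y'\ge W-C\iota^2K\ell/a,\qquad\|Zv-Rv\|=\|Uv-v\|\le2\delta\|v\|\quad(v\in\mathcal Y').\tag{14}$$
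If $p\le k^{1/3}$, then $\dim\mathcal Y'\le8Kp\le8K\ell/a$ and we are done. So assume $p>k^{1/3}$, which gives $\ell\ge ak^{1/3}$.

*Simulation by probes.* Queries in steps 2 and 3 may return to earlier periods, whose stages carry information about $R$. By (R2), at most one hop per register has $\alpha>0$ at a given point. All derivatives of $\alpha$ vanish where $\alpha\in\{0,1\}$. Hence an answer depends on at most $H+1$ leaves. Let $\mathcal I$ be the set of stages of earlier periods that are used, and put $P=16\iota Kp$. Then $3|\mathcal I|\le P\le n_0/10$.

Steps 2 and 3 can be simulated with at most $P$ probes, given the following data.

- All the $Z_j$, all secrets, and $\zeta$.
- A *hint*, consisting of the time and memory state at the end of step 1, the rounded vectors of the stages of period $j^*$ before $i^*$, and the $\tilde b^q$.
- The vectors $v_i$ for $i\in\mathcal I$, and the restriction of $R$ to $\mathcal Y_0=\operatorname{span}\{v_i,U_jv_i,U_j^2v_i:i\in\mathcal I\}$, where $j$ is the period of $i$.

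For the last item, note that three adaptive products with $R$ or $R^*$ give $U_j^{-1}v_i$, $U_jv_i$ and $U_j^2v_i$. These determine $b_i$, $x_i$ and $e_i$. For each $y$ we probe $y_1$ and $Z^*y_2$ on side 1, and $Zy_1$ and $y_2$ on side 2. Thus $\mathcal Y_1=\mathcal Y$ and $\mathcal Y_2=Z\mathcal Y$.

On regular instances there are at most $\exp\widetilde O(M+nK)$ possible pairs of a hint and a set $\mathcal I$. Fix one pair. Run the simulation with it, stopping if a stage of an earlier period outside $\mathcal I$ is needed. Let $\mathcal B$ be the exceptional event of Lemma 7 for this procedure.

*Removing the bias on $R$.* We cannot apply Lemma 7 yet, because conditioning on the $v_i$ biases $R$. By (2), $e_i$ is a constant multiple of $\pi(U_j)v_i$, where
$$\pi(U)=(I-r_1U)(I-rU^*)(I-rU).$$
So, given $R$ and $Z_j$, the density of $v_i$ is a fixed constant times
$$|\det\pi(U_j)|^2\,e^{-n\|e_i\|^2}.$$
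The exponential factor is determined by $v_i$, $Z_j$ and the three products above.

Let $\Theta=\prod_{i\in\mathcal I}|\det\pi(U_j)|^2$. Let $\mathbb Q$ be the finite measure with density $1/\Theta$ relative to the true law. Under $\mathbb Q$, given the data listed above, $R$ is Haar subject only to its restriction to $\mathcal Y_0$, while $G$ and $Q_1$ keep their laws. Lemma 7 therefore gives $\mathbb Q(\mathcal B)\le\iota^4e^{-n_0E}\,\mathbb E\Theta^{-1}$. By Cauchy–Schwarz,
$$\Pr[\mathcal B]\le\big(\iota^4e^{-n_0E}\,\mathbb E\Theta\ \mathbb E\Theta^{-1}\big)^{1/2}.$$
The $U_j$ are independent Haar unitaries. If $\mathcal I$ contains $m_j\le m$ stages of period $j$, then (F4) gives
$$\mathbb E\Theta^{\pm1}\le\prod_j\ell^{9m_j^2}\le\ell^{9mP}=\exp\widetilde O(nK).$$
Choose $E=\widetilde O(k+K)$ large enough. A union bound over all pairs then shows that (8) holds for the actual experiment, except with negligible probability.

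*Conclusion.* Apply (8) to the pairs $(v,Zv)$ with $v\in\mathcal Y'$. By (14), on a subspace $\mathcal Y''\subset\mathcal Y'$ of codimension at most $C(E+P\sqrt z)$,
$$\operatorname{dist}(v,\mathcal Z)\le C(\delta+1/\iota)\|v\|.\tag{15}$$

Let $\mathcal X$ be the spectral subspace of $U$ for the eigenvalues with $|1-\lambda|\le\sqrt\delta$. By (14), each $v\in\mathcal Y''$ is within $2\sqrt\delta\|v\|$ of $\mathcal X$. By (R3), $\dim\mathcal X\le C\sqrt\delta\,n$.

For fixed $\mathcal I$, the matrix $U$ is independent of $\mathcal Z$, and $\dim\mathcal Z\le0.6n$. Given its dimension, $\mathcal X$ is a uniformly random subspace. A fixed unit vector of $\mathcal X$ has distance at least $1/2$ from $\mathcal Z$, except with probability $e^{-cn}$. For small $\delta$, a $1/4$-net shows that all unit vectors of $\mathcal X$ have distance at least $1/4$, with the same kind of probability. This survives a union bound over the at most $e^{\iota P}$ sets $\mathcal I$.

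Together with (15), this forces $\mathcal Y''=\{0\}$. Hence
$$W\le C\iota^2K\ell/a+\widetilde O\big(k+K+Kp\sqrt z\big).$$
Finally, $k\le\ell^3/a^3=K\ell/a^4$ and $K\le K\ell/a$. Also $p\sqrt z=\widetilde O(a^{3/2}\ell p/\sqrt\kappa)=\widetilde O(\ell/a)$. ∎

We can now prove Theorem 1.

*Proof of Theorem 1.* By (11) and Lemmas 8 and 9, each stage is fast with probability $\widetilde O(1/a)$. This is at most $1/100$ when $C_1$ is large.

Suppose the ideal run ends within $2^Hp/8$ queries. Then at most one eighth of the stages last more than $p$ steps, and at most one eighth of the periods last more than $mp$ steps. So at least three quarters of the stages are fast. By Markov's inequality, this has probability at most $1/75$.

By Lemma 3, with probability at least $0.98$ the instance is regular and none of the first $2^Hp/8$ queries has $\|\nabla f\|\le1/100$. Averaging over the seed gives one regular instance on which the algorithm fails with probability at least $9/10$.

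It remains to rescale. Put $s=100a^{C_2}\sqrt{\epsilon/\rho}$ and $\hat f(x)=100\epsilon s\,f(x/s)$. By Lemma 1 and the choice of $H$, the function $\hat f$ satisfies Assumption 1. Also $\|\nabla\hat f(x)\|\le\epsilon$ exactly when $\|\nabla f(x/s)\|\le1/100$. Since $2^Hp/8\ge a^{-O(1)}T\min\{\sqrt\kappa,d/k^{2/3}\}$, the theorem follows. ∎

### 4.2 Discussion on the Role of Memory

The exponent $2/3$ has the following informal explanation, in which we ignore logarithms. A memory of $k$ vectors allows only about $k$ useful applications of $R$ in every $d$ queries, provided $\kappa$ is large. The Lipschitz condition on the Hessian allows us to replace a term of norm $m$ once every $m$ stages. Each stage then needs $\sqrt m$ applications of $R$, alternating with the new matrix. So a period needs $m^{3/2}$ applications. With $m=k^{2/3}$, a period costs $d$ queries and a stage costs $d/k^{2/3}$.

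An algorithm that stores all of $R$ pays only for the new matrix. This corresponds to $k=d$ and gives the quasi-Newton cost $d^{1/3}$ per stage.

### 4.3 Proof of Theorem 2

Use the matrix $A$ of Section 3.1 with $n=\lfloor d/2\rfloor$, $\mu=1$, and $\kappa/\iota^8$ in place of $\kappa$. If $d$ is odd, append one coordinate on which $A=1$ and $b=0$. Under (R1) we have $I\preceq A\preceq\kappa I$, and conditioning on (R1) changes probabilities negligibly. Let $b$ be Gaussian of variance $1/n$.

Let $k=M/d$ and $K=\lceil ak\rceil$. We may assume $1\le p\le a^{-2}\min\{\sqrt\kappa,d/k\}$. Fix the seed. Run the algorithm on $K$ independent right-hand sides with the same stored bits, and also query each output. This makes $P=K(p+1)\le n_0/10$ queries. Apply Lemma 6 with $E=\widetilde O(k)$ and a union bound over the $2^M$ stored strings. Then (7) holds outside codimension $\widetilde O(k+Kp/\sqrt\kappa)=\widetilde O(K/a)$.

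Let $X$ and $B$ hold the outputs and right-hand sides of the $K'$ successful runs, and let $\Pi$ project onto $\ker G$. Except with negligible probability, the columns of $B$ have norm at most $2$ and all singular values of $\Pi B$ are at least $1/2$. Since $\Pi A=\Pi$,
$$\|\Pi X-\Pi B\|_F\le0.02\sqrt{K'},\qquad\|AX\|_F\le3\sqrt{K'} .$$
So on a coefficient subspace of dimension at least $K'/2$ we have $\|Xc\|\ge\|c\|/4$ and $\|AXc\|\le6\|c\|$. Its image under $X$ has the same dimension and satisfies $\|Au\|\le24\|u\|$. By (7), this image meets $\mathcal U'$ only at $0$.

Thus $K'=\widetilde O(K/a)$. The success probability $\mathbb EK'/K$ is therefore at most $1/10$ when $C_1$ is large. ∎

## 5 Conclusion

We proved a memory-query tradeoff for finding stationary points under Lipschitz gradient and Hessian, valid for all randomized algorithms. With nearly linear memory, the rate of restarted AGD cannot be improved by more than logarithms once $d\ge\epsilon^{-1/4}$. Reaching the quasi-Newton rate requires nearly quadratic memory. It remains open to remove the logarithms, and to decide whether an algorithm with bounded precision attains the bound for intermediate $M$.
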